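\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Auteq}{Auteq}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Supp}{Supp}
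\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\hgt}{ht}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Generators and relations for autoequivalences of derived categories of projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For any smooth projective surface, we give a presentation of the group of derived autoequivalences which fix the structure sheaf of a general point. The generators are line bundles and twists along $(-2)$-curves, and every defining relation involves at most two curves. The configuration of $(-2)$-curves is arbitrary. We deduce a description of the whole autoequivalence group whenever the canonical class is not numerically trivial.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivations and results}

Let $S$ be a smooth complex projective surface, and let $\Auteq D(S)$ be the group of autoequivalences of its bounded derived category. If $\pm K_S$ is ample, this group consists of line bundles, automorphisms and shifts \cite{BO01}. Each $(-2)$-curve $C$ contributes further elements, the twist functors
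$$
T_{C,a}:=T_{\OO_C(a)}\qquad (a\in\Z)
$$
of Seidel and Thomas \cite{ST01}, and a minimal elliptic fibration contributes relative Fourier--Mukai transforms. To determine $\Auteq D(S)$ when $K_S\not\equiv 0$, one has to answer two questions.

The first is whether these functors generate the group. Ishii and Uehara treat chains of $(-2)$-curves \cite{IU05}, and Broomhead and Ploog treat toric surfaces \cite{BP14}. Uehara formulates a conjecture for elliptic surfaces, and proves it when the reducible fibers are non-multiple cycles \cite[Conjecture 1.1, Theorem 1.3]{Ue16}. For the remaining surfaces with $K_S\not\equiv 0$ he formulates \cite[Conjecture 1.2]{Ue19}, and proves it for chains.

The second question is which relations hold, and those conjectures do not address it. The action of the finite braid group is faithful in type $A$ \cite{ST01} and in types $D$, $E$ \cite{BT11}. The action of the affine braid group is faithful in type $A$ \cite{IUU10}. For cycles on elliptic surfaces, Arai compares the twists with mapping classes of punctured tori \cite{Ar23}. On a rational or non-minimal surface, however, there may be infinitely many $(-2)$-curves. Their intersection form may be indefinite, and $\omega_S$ need not be trivial near them.

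In this article we find all the relations, for every configuration. Put
$$
G(S):=\{\Phi\in\Auteq D(S)\mid \Phi(\OO_p)\cong\OO_p\text{ for all $p$ in a non-empty open set}\}.
$$

\begin{thm}\label{thm:main}
Let $S$ be any smooth projective surface. The group $G(S)$ is generated by $\Pic S$ and the functors $T_{C,a}$. Together with the group law of $\Pic S$, the following is a complete set of relations:
\begin{align}
L\,T_{C,a}\,L^{-1}&=T_{C,a+L\cdot C} && (L\in\Pic S),\tag{R1}\\
T_{C,a-1}\,T_{C,a}&=\OO_S(C), \tag{R2}\\
T_{C,a}\,T_{C',b}&=T_{C',b}\,T_{C,a} && (C\cdot C'=0),\tag{R3}\\
T_{C,a}\,T_{C',b}\,T_{C,a}&=T_{C',b}\,T_{C,a}\,T_{C',b} && (C\cdot C'=1).\tag{R4}
\end{align}
More generally, take a set $J$ of $(-2)$-curves and a subgroup $\Lambda\subset\Pic S$ containing their classes. Then the subgroup generated by $\Lambda$ and the $T_{C,a}$ with $C\in J$ is presented by the same relations among these generators.
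\end{thm}

Write $\Gamma(\Lambda)$ for the abstract group with this presentation when $J$ is the set of all $(-2)$-curves.

\begin{thm}\label{thm:auteq}
Suppose that $K_S\not\equiv 0$.
\begin{enumerate}
\item If $S$ has no relatively minimal elliptic fibration, then
$$
\Auteq D(S)\cong(\Gamma(\Pic S)\rtimes\Aut S)\times\Z[1].
$$
Here $\varphi\in\Aut S$ acts by $L\mapsto\varphi_*L$ and $T_{C,a}\mapsto T_{\varphi(C),a}$.
\item If $S$ has such a fibration, let $\Lambda$ be the group of line bundles of fiber degree $0$. Then there is an exact sequence
\begin{align*}
1\to(\Gamma(\Lambda)&\rtimes\Aut S)\times\Z[2]\to\Auteq D(S)\\
&\to\Bigl\{\begin{pmatrix}c&a\\ d&b\end{pmatrix}\in\SL(2,\Z)\Bigm| d\in\lambda_S\Z,\ J_S(b)\cong S\Bigr\}\to 1.
\end{align*}
Here $\lambda_S$ is the least positive fiber degree of a divisor, and $J_S(b)$ is the relative Jacobian of degree $b$.
\end{enumerate}
\end{thm}

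\begin{rem}
\begin{enumerate}
\item The group $G(S)$ depends only on $\Pic S$, its intersection form and the classes of the $(-2)$-curves. Cycles, tangencies, triple points and multiple fibers produce no further relation.
\item If one forgets the relations, Theorem \ref{thm:auteq} gives the two conjectures of Uehara quoted above. The right-hand term in (ii) is already determined in \cite{Ue16}.
\item For an ADE configuration, (R1)--(R4) present an extended affine braid group. In general they present a Kac--Moody analogue of it, of the kind studied by van der Lek \cite{Le83}.
\item We do not compute the extension in Theorem \ref{thm:auteq} (ii). When $K_S\equiv0$, our result describes the subgroup $G(S)$ only.
\end{enumerate}
\end{rem}

\subsection{Outline of the proof of Theorem \ref{thm:main}}

Consider the poset of cosets $\Gamma_Ig$ in the abstract group, where $I$ runs over the ADE configurations. We attach a height to each coset. It is read from the top cohomology sheaf of $g(\OO_R)$, for an ample curve $R$, after contracting the curves in $I$.

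At a local minimum of the height, the top cohomology object $F$ satisfies a lower bound for $\dim\Ext^1(-,F)$ in terms of intersection numbers on the contracted surface (Proposition \ref{prop:tight}). We use this bound twice. First, it shows that minima come only from line bundles, which gives the generators. Second, it shows that the cosets descending from a given one form a connected set. Every path in the poset can then be pushed down to the minimum, which gives the relations. The second step requires the ADE case, which we prove beforehand by a similar argument with modules in place of sheaves.

Several ingredients are borrowed. The poset is modelled on that of Charney and Davis \cite{CD95}, and the descent on \cite{BB97}. The idea of ordering such a poset by harmonic heights is due to \cite{OA26}, where it is applied to Artin groups; we use no result of that paper. Measuring cohomology sheaves by their generic lengths, and Lemma \ref{lem:ss}, come from \cite{IU05}. Extreme cohomological degrees are the tool of \cite{BT11}. Lemma \ref{lem:tilt} (i)--(iii) and the polytope in \S\ref{sec:ADE} are familiar for preprojective algebras \cite{IR08,BKT14}.

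In \S\ref{sec:prelim} we collect preliminaries, and in \S\ref{sec:top} we study top cohomology objects. The ADE case is treated in \S\ref{sec:ADE} and the general case in \S\ref{sec:general}. We deduce the theorems in \S\ref{sec:proof}, and give examples in \S\ref{sec:examples}.

\subsection{Notation and conventions}

We work over $\C$. Cohomology sheaves are denoted by $H^k$, and cohomology objects for other t-structures by $\cH^k$. An object is \emph{thin} if its support has dimension at most one. For thin objects $\alpha,\beta$, one of which has compact support, Riemann--Roch gives
\begin{equation}\label{eq:euler}
\chi(\alpha,\beta)=-c_1(\alpha)\cdot c_1(\beta).
\end{equation}
The twist along a spherical object $\sigma$ is defined by the triangle
$$\mathbb R\!\Hom(\sigma,\alpha)\otimes\sigma\to\alpha\to T_\sigma\alpha.$$

For a finite set $J$ of irreducible curves, $Z_J$ is their union. We write $\Gamma_J$ for the abstract group generated by $\Pic S$ and symbols $T_{C,a}$, for the $(-2)$-curves $C\in J$, subject to (R1)--(R4). An \emph{ADE configuration} is a finite set of $(-2)$-curves with negative definite intersection matrix. It may be empty or disconnected.

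\section{Preliminaries}\label{sec:prelim}

\subsection{Autoequivalences fixing a general point}

For $\Phi\in G(S)$, put $Z(\Phi):=\{p\mid\Phi(\OO_p)\not\cong\OO_p\}$. Clearly $Z(\Phi)=Z(\Phi^{-1})$.

\begin{lem}\label{lem:locus}
\begin{enumerate}
\item For $p\in Z(\Phi)$, the support of $\Phi(\OO_p)$ is a connected curve through $p$ contained in $Z(\Phi)$. The set $Z(\Phi)$ is a finite union of curves $C$ with $K_S\cdot C=0$.
\item There is a line bundle $L$ on $U=S\setminus Z(\Phi)$ with $\Phi(\alpha)|_U\cong\alpha|_U\otimes L$ for all $\alpha$. If $Z(\Phi)=\emptyset$, then $\Phi\in\Pic S$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The object $\Phi(\OO_p)$ is orthogonal to $\OO_q$ for $q\notin Z(\Phi)$, so its support lies in $Z(\Phi)$. The support is connected because the object is indecomposable. By semicontinuity, $\Hom^j(\Phi(\OO_p),\OO_p)\neq0$ for $j=0,2$. So the support contains $p$. If it were $\{p\}$, then $\Phi(\OO_p)\cong\OO_p[k]$ by \cite[Lemma 4.5]{Hu06}, and the same non-vanishing would force $k=0$. Finally $\Phi(\OO_p)\otimes\omega_S\cong\Phi(\OO_p)$, so $K_S$ has degree $0$ on every component of the support (see \cite[\S2.2]{Ue19}).

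(ii) The kernel of $\Phi$ is supported on the union of the diagonal and $Z(\Phi)\times Z(\Phi)$. Over $U$ it is a flat family with fibers $\OO_p$, hence a line bundle on the diagonal.
\end{proof}

Put $G_J:=\{\Phi\in G(S)\mid Z(\Phi)\subset Z_J\}$. The relations (R1), (R3), (R4) hold by \cite{ST01}, and (R2) holds by \cite[Lemma 4.15]{IU05}. So we have a homomorphism $\Gamma_J\to G_J$.

\subsection{Hearts of dimension two}

Let $\cA$ be the heart of a bounded t-structure $(\cD^{\le0},\cD^{\ge0})$ such that $\Hom^k(\cA,\cA)=0$ for $k>2$.

\begin{lem}\label{lem:ss}
\begin{enumerate}
\item $\Ext^1(\cH^kM,\cH^lE)$ is a subquotient of $\Hom^{l-k+1}(M,E)$.
\item Suppose that $E\in\cD^{\le b}$, and put $F=\cH^bE$. If $\Hom(\cH^{k-1}M,F)=0$, then $\Ext^2(\cH^kM,F)$ is a subquotient of $\Hom^{b-k+2}(M,E)$.
\end{enumerate}
\end{lem}

\begin{proof}
The spectral sequence
$$E_2^{p,q}=\bigoplus_k\Ext^p(\cH^kM,\cH^{k+q}E)\Longrightarrow\Hom^{p+q}(M,E)$$
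has only the columns $p=0,1,2$. This gives (i). For (ii), compare it with the spectral sequence for $F[-b]$ by the map $E\to F[-b]$. We see that the image of $d_2$ projects to zero in the summand $\Ext^2(\cH^kM,F)$.
\end{proof}

In particular, for an effective divisor $P$ and a thin object $\alpha$ on $S$, we get
\begin{equation}\label{eq:curve}
\dim\Hom^{k+1}(\OO_P,\alpha)\ge P\cdot c_1(H^k\alpha).
\end{equation}
Equality holds if $P$ contains no associated point of the cohomology sheaves of $\alpha$. Indeed, the cohomology sheaves of $\alpha|_P$ are then the finite length sheaves $(H^k\alpha)|_P$.

We also recall a fact on tilting \cite{HRS96}. Let $\cB\subset\cD^{[0,1]}$ be another heart. Then $\cA$ has a torsion pair with torsion class $\cA\cap\cB[1]$ and torsion free class $\cA\cap\cB$, and $\cA\cap\cB$ is closed under quotients in $\cB$. An object $E\in\cD^{\le0}$ has no $\cB$-cohomology in positive degrees, and its $\cB$-cohomology in degree $0$ is the torsion free quotient of $\cH^0E$.

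\subsection{Perverse coherent sheaves}\label{subsec:per}

Let $I$ be an ADE configuration and $f\colon S\to\bar S$ its contraction. We use the heart $\cA=\cA_I:={}^0\mathrm{Per}(S/\bar S)$, and the following results of Van den Bergh \cite[Theorem A, \S3.1, \S3.2, \S3.5]{VdB04}.
\begin{itemize}
\item There is a torsion pair $(\mathcal T_0,\mathcal F_0)$ in $\Coh S$, with $\mathcal F_0$ supported on $Z_I$, such that $\cA$ is the extension closure of $\mathcal F_0[1]$ and $\mathcal T_0$.
\item $\cA$ is equivalent to the category of coherent modules over a coherent sheaf of algebras on $\bar S$. Over an affine open subset of $\bar S$ it has a projective generator which is a vector bundle.
\item The simple objects supported on $Z_I$ are $\OO_C(-1)$ for $C\in I$, and $\omega_\theta[1]$ for the fundamental cycles $\theta$ of the connected components of $Z_I$.
\end{itemize}
Since $\omega_S$ is pulled back from $\bar S$, Serre duality shows that $\cA$ has dimension two. The same holds over any open subset of $\bar S$.

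Let $\Sigma$ be the set of simple objects just listed. They are spherical. The form $\chi$ on $\Z^\Sigma$ is a sum of affine Cartan forms, one for each connected component, and its radical is the kernel of $c_1\colon\Z^\Sigma\to\Z^I$. Let $\Br_\Sigma$ be the corresponding abstract Artin group. It acts on $D(S)$ by twists, and we write $T_\sigma$ for its generators as well.

For $\Omega\subset\Sigma$, we denote by $\Br_\Omega\subset\Br_\Sigma$ the subgroup, by $W_\Omega$ the Weyl group, and by $\cC_\Omega\subset\cA$ the Serre subcategory generated by $\Omega$. The group $\Br_\Omega$ does not change cohomology objects modulo $\cC_\Omega$. For $w\in W_\Omega$, let $T_w\in\Br_\Omega$ be the lift of a reduced word; it acts on classes by $w$. We write $W_I$ for the finite Weyl group of $\{\OO_C(-1)\mid C\in I\}$.

\begin{lem}\label{lem:tilt}
Take $\sigma\in\Omega$, $w\in W_\Omega$ and $E\in\cD^{\le0}$, and put $F=\cH^0E$.
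\begin{enumerate}
\item $T_\sigma$ preserves $\cD^{\ge0}$, and $T_\sigma^{-1}$ preserves $\cD^{\le0}$. We have $T_\sigma E\in\cD^{\le0}$ if and only if $\Hom(F,\sigma)=0$.
\item $T_w\cA\subset\cD^{[0,1]}$. The object $T_w^{-1}\sigma$ lies in $\cC_\Omega$ if $\ell(s_\sigma w)>\ell(w)$, and in $\cC_\Omega[1]$ otherwise.
\item Let $A_w\subset F$ be the torsion part for the heart $T_w\cA$. Then $A_w\in\cC_\Omega$ and $\cH^0(T_w^{-1}E)=T_w^{-1}(F/A_w)$. If $T_wE\in\cD^{\le0}$, then $T_w$ sends every quotient of $F$ into $\cA$.
\item If $w\in W_I$, then $T_w(\Coh S)\subset\cD^{[0,1]}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $A\in\cA$, the evaluation $\Hom(\sigma,A)\otimes\sigma\to A$ is injective. Hence $T_\sigma A\in\cD^{[0,1]}$ and $\cH^1(T_\sigma A)=\Hom(A,\sigma)^\vee\otimes\sigma$. The assertions follow.

(ii) Suppose that the first assertion holds for $w$. The simple object $\sigma$ is torsion or torsion free for $T_w\cA$. So $T_w^{-1}\sigma$ lies in $\cA$ or in $\cA[1]$, according to the sign of the root $w^{-1}[\sigma]$. This is the second assertion for $w$. If $\ell(s_\sigma w)>\ell(w)$, it gives $\Hom(T_wA[1],\sigma)=0$ for $A\in\cA$. By (i), the first assertion then holds for $s_\sigma w$.

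(iii) Apply the fact on tilting to $T_w\cA$. For the last statement, note that $\cH^1(T_wF)=\cH^1(T_wE)=0$, and that $\cA\cap T_w^{-1}\cA$ is closed under quotients in $\cA$.

(iv) By (ii), it suffices to show that $T_w(N[1])\in\cD^{\le0}$ for $N\in\mathcal F_0$. This follows from (i) by induction on $\ell(w)$. Indeed, for $\sigma=\OO_C(-1)$ with $\ell(s_\sigma w)>\ell(w)$, the object $T_w^{-1}\sigma$ is a sheaf by (ii), so it receives no non-zero map from $N[1]$.
\end{proof}

\begin{lem}\label{lem:bernstein}
The action of $\Br_\Sigma$ factors through a homomorphism $\Br_\Sigma\to\Gamma_I$, whose image is the normal subgroup generated by the $T_{C,a}$.
\end{lem}

\begin{proof}
By (R3) we may assume that $Z_I$ is connected. We use the Bernstein presentation of the affine Artin group (\cite{Le83}, \cite[Proposition 3.4]{IS20}). It is generated by the finite Artin group, with generators $T_C$, and the root lattice $\{X_\lambda\mid\lambda\in\Z^I\}$. The relations are
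$$
T_CX_\lambda=X_\lambda T_C\quad(\lambda\cdot C=0),\qquad T_CX_\lambda T_C=X_{\lambda+C}\quad(\lambda\cdot C=1),
$$
and the affine generator is $X_\theta T_{s_\theta}^{-1}$. (The convention with the opposite order is obtained by reversing all words.) By (R1)--(R4), we may send $T_C$ to $T_{C,-1}$ and $X_\lambda$ to $\OO_S(\lambda)$. By (R2) the image is generated by the $T_{C,a}$, and by (R1) it is normal.

It remains to see that the affine generator acts as the twist along $\omega_\theta$. Choose roots $\theta_0=C_0$ and $\theta_k=\theta_{k-1}+C_k$ with $\theta_{k-1}\cdot C_k=1$ and $\theta_r=\theta$. The space $\Hom^*(\OO_{C_k}(-1),\omega_{\theta_{k-1}})$ is spanned by the non-split extension
$$0\to\omega_{\theta_{k-1}}\to\omega_{\theta_k}\to\OO_{C_k}(-1)\to0.$$
So $\omega_{\theta_k}=T_{C_k}\omega_{\theta_{k-1}}$. The twist along $\omega_{\theta_0}=\OO_{C_0}(-2)$ is $X_{\theta_0}T_{C_0}^{-1}$. Conjugating it successively, we find that the twist along $\omega_\theta$ is
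$$X_\theta\,T_{C_r}^{-1}\cdots T_{C_0}^{-1}\cdots T_{C_r}^{-1}.$$
This equals $X_\theta T_{s_\theta}^{-1}$, because $\ell(s_\theta)=2r+1$.
\end{proof}

\subsection{Heights of cosets}\label{subsec:height}

Let $V$ be a $\Q$-vector space with a symmetric form and a basis $\{e_j\}$ such that $(e_i,e_j)\le0$ for $i\neq j$. A vector is \emph{effective} if its coefficients are non-negative. Fix a finite set $J$ of indices, and let $|v|$ be the sum of the coefficients of $v$ at $J$. A subset $I\subset J$ is \emph{of finite type} if the form is positive definite on its span $\Q^I$. In that case $\pi_I$ denotes the projection onto $(\Q^I)^\perp$ along $\Q^I$.

\begin{lem}\label{lem:harmonic}
Let $v$ be effective and $I$ of finite type.
\begin{enumerate}
\item $\pi_Iv$ is effective, and depends only on the coefficients of $v$ outside $I$.
\item Write $v-\pi_Iv=\sum_{j\in I}h_je_j$. For $I'\subset I$, there are $a_j,c_j>0$ with
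$$
|\pi_{I'}v|-|\pi_Iv|=\sum_{j\in I\setminus I'}a_j\,(e_j,\pi_{I'}v)=\sum_{j\in I\setminus I'}c_jh_j .
$$
\item Put $J_+=\{j\in J\mid(e_j,v)>0\}$. If $(e_j,v)\ge0$ for all $j\in I$, then $I\cup J_+$ is of finite type.
\end{enumerate}
\end{lem}

\begin{proof}
The dual basis $\{\varpi_j\}$ of $\Q^I$ consists of effective vectors, which gives (i). For (ii), write
$$\pi_{I'}v-\pi_Iv=\sum_{j\in I\setminus I'}(e_j,\pi_{I'}v)\varpi_j=\sum_{j\in I\setminus I'}h_j\,\pi_{I'}e_j.$$
For (iii), take a connected component $N$ of $I\cup J_+$ meeting $J_+$, and let $u$ be the part of $v$ supported on $N$. Then $(e_j,u)\ge0$ for $j\in N$, with at least one strict inequality. By connectedness all coefficients of $u$ on $N$ are positive, and as in Zariski's lemma the form is positive definite on $N$.
\end{proof}

Now let $\Gamma$ be a group generated by subgroups $\Gamma_I$, indexed by the subsets of finite type and increasing with $I$. Let $\cX$ be the set of pairs $x=(I,\Gamma_Ig)$, ordered by inclusion. We call $x$ a \emph{coset of type $I$}. The poset $\cX$ is connected.

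Suppose that we are given effective vectors $d^k(g)$ for $g\in\Gamma$ and $k\ge0$, which vanish for $k\gg0$. Suppose also that their coefficients outside $I$ depend only on $\Gamma_Ig$. Let $b(x)$ be the largest $k$ with $\pi_Id^k(g)\neq0$, or $0$ if there is none. Put
$$
v(x):=\pi_Id^{b(x)}(g),\qquad \hgt(x):=(b(x),|v(x)|).
$$
Heights are ordered lexicographically. They form a well-ordered set, since the denominators are bounded when the $d^k(g)$ are integral, as they will be. Define
$$
\cX_0:=\{x\mid\hgt(x)=(0,0)\},\qquad L(x):=\{y<x\mid\hgt(y)<\hgt(x)\}.
$$
We say that $x$ is
\begin{itemize}
\item \emph{nef} if $(e_j,v(x))\le0$ for all $j\in J$,
\item \emph{semistable} if $L(x)=\emptyset$,
\item \emph{stable} if $\hgt(y)>\hgt(x)$ for all $y<x$.
\end{itemize}

\begin{rem}\label{rem:stable}
If $y<x$, then $b(y)\ge b(x)$. Suppose that equality holds, and that $y$ has type $I'$. The coefficients of $v(y)-v(x)$ at $I\setminus I'$ are $\ge0$ if $x$ is semistable, and $>0$ if $x$ is stable. To see this, apply Lemma \ref{lem:harmonic} (ii) to the cosets of type $I\setminus\{j\}$ between $y$ and $x$.

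It follows that a semistable $x$ contains a stable $y$ with the same $b$ and $v$. Indeed, take a minimal $y\le x$ of the same height.
\end{rem}

\begin{prop}\label{prop:morse}
Suppose that $L(x)$ is non-empty and connected for every nef $x\notin\cX_0$. Then $\cX_0$ is connected.
\end{prop}

\begin{proof}
Give $x$ the value $(\hgt(x),-\#I)$. Distinct comparable cosets have distinct values. The cosets which are comparable with $x$ and have smaller value form the set $L(x)\cup U(x)$, where
$$U(x)=\{y>x\mid\hgt(y)\le\hgt(x)\}.$$
We claim that this set is connected for $x\notin\cX_0$. Every element of $L(x)$ is comparable with every element of $U(x)$. So it suffices that one of the two sets be non-empty and connected. For nef $x$ this is the assumption.

Otherwise $J_+=\{j\mid(e_j,v(x))>0\}$ is non-empty, and the coset of type $I\cup J_+$ above $x$ lies in $U(x)$. Let $y\in U(x)$ have type $I''$. By Lemma \ref{lem:harmonic} (ii), there is $j\in I''\setminus I$ with $(e_j,v(x))\ge0$. By Lemma \ref{lem:harmonic} (ii) and (iii), the types
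$$I''\supset I\cup\{j\}\subset I\cup J_+\cup\{j\}\supset I\cup J_+$$
define a path in $U(x)$. This proves the claim.

Join two elements of $\cX_0$ by a path in $\cX$. If the path leaves $\cX_0$, the claim allows us to replace each vertex of maximal value by a path of smaller values. This process terminates by well-ordering.
\end{proof}

\section{Top cohomology objects}\label{sec:top}

In this section we fix an ADE configuration $I$ and use the notation of \S\ref{subsec:per}. We work on $S$, or on the preimage of an open subset of $\bar S$ containing $f(Z_I)$. Fix an object $E$ and an integer $b$. An element $g\in\Br_\Sigma$ is \emph{admissible} if $gE\in\cD^{\le b}$. It is \emph{$\Omega$-full} if moreover every $\sigma\in\Omega$ is a quotient of $\cH^b(gE)$.

\subsection{Full elements}

We consider the following condition, which is preserved by shifts and by $\Br_\Sigma$.
\begin{itemize}
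\item[(A)] There is $n\ge0$ such that every spherical object $\beta$ supported on $Z_I$ with $\Hom^{\le0}(E,\beta)=0$ lies in $\cD^{\ge-n}$.
\end{itemize}

\begin{lem}\label{lem:full}
Suppose that $E\in\cD^{\le b}$ satisfies (A). Suppose that for each admissible $g\in\Br_\Omega$, there are only finitely many $w\in W_\Omega$ such that $T_wg$ is admissible. Then $\Br_\Omega$ contains an $\Omega$-full element.
\end{lem}

\begin{proof}
We may assume that $b=0$. Choose $w\in W_\Omega$ of maximal length with $T_wE\in\cD^{\le0}$. By Lemma \ref{lem:tilt} (i) and (ii),
\begin{equation}\label{eq:round}
\sigma\in\Omega,\quad \Hom(T_wE,\sigma)=0\quad\Longrightarrow\quad T_w^{-1}\sigma\in\cC_\Omega[1].
\end{equation}
Let $\cV(E)$ be the class of objects $\beta$ with cohomology in $\cC_\Omega$ and $\Hom^{\le0}(E,\beta)=0$. It is closed under $[-1]$, and $\cV(T_wE)=T_w\cV(E)$.

We claim that $T_w\beta\in\cD^{\ge1}$ for $\beta\in\cV(E)\cap\cD^{\ge0}$. We know that $T_w\beta\in\cD^{\ge0}$. If $\cH^0(T_w\beta)$ had a simple subobject $\sigma$, then $\Hom(T_wE,\sigma)=0$. By \eqref{eq:round}, we would get a non-zero map from an object of $\cA[1]$ to $\beta$, which is absurd.

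So $T_w$ sends $\cV(E)\cap\cD^{\ge-k}$ into $\cD^{\ge1-k}$ for all $k\ge0$. Replace $E$ by $T_wE$, and repeat. After $n+1$ steps all spherical objects of $\cV(E)$ lie in $\cD^{\ge1}$. Then no $\sigma\in\Omega$ belongs to $\cV(E)$, which is the assertion.
\end{proof}

A \emph{move} is a step $g\to T_\sigma g$ between admissible elements, with $\sigma\in\Omega$. By Lemma \ref{lem:tilt} (i), an admissible element is $\Omega$-full exactly when no move starts from it. The next lemma is an instance of the polygon property of \cite{Er96}.

\begin{lem}\label{lem:confluence}
Suppose that $\{\sigma,\tau\}$ is of finite type whenever $g\to T_\sigma g$ and $g\to T_\tau g$ are both moves. Let $g_+$ be $\Omega$-full, let $\Omega'\subset\Omega$ be of finite type, and let $g,g'$ be admissible elements of the same coset of $\Br_{\Omega'}$. Then $g$ reaches $g_+$ by moves if and only if $g'$ does.

In particular, if $\Omega$ is of finite type, each coset of $\Br_\Omega$ contains at most one $\Omega$-full element.
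\end{lem}

\begin{proof}
We show by induction on $n$ that if $g$ reaches $g_+$ in $n$ moves, then after any move $g\to T_\tau g$ it does so in $n-1$ moves. Let $g\to T_\sigma g$ be the first of the given moves. We may assume that $\sigma\neq\tau$. Then $\cH^b(gE)$ has no non-zero map to $\cC_{\{\sigma,\tau\}}$. By Lemma \ref{lem:tilt} (i) and (ii), $T_ug$ is admissible for all $u\in W_{\{\sigma,\tau\}}$. Let $u_0$ be the longest element. By induction, $T_{u_0}g$ reaches $g_+$ in $n-\ell(u_0)$ moves. Hence $T_\tau g$ reaches it in $n-1$ moves.

Thus the property of reaching $g_+$ is the same at both ends of a move. Let $w_0$ be the longest element of $W_{\Omega'}$. For $m\gg0$, both $g$ and $g'$ are obtained from $T_{w_0}^{-2m}g$ by positive words. These words consist of moves, because each $T_\sigma^{-1}$ preserves admissibility.
\end{proof}

\subsection{Tight objects}

Let $F\in\cA$ be thin with compact support, and let $D$ be a $\Q$-divisor with compact support. We say that $F$ is \emph{$D$-tight} if every thin $B\in\cA$ with $\Ext^2(B,F)=0$ satisfies
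\begin{equation}\label{eq:tight}
\dim\Ext^1(B,F)\ge c_1(B)\cdot D,
\end{equation}
with equality only if $\Hom(B,F)=0$. The next lemma shows how this notion is used.

\begin{lem}\label{lem:layers}
Suppose that $E\in\cD^{\le b}$ and that $F=\cH^bE$ is $D$-tight. Let $M$ be thin, and put $B_k=\cH^kM$. Let $n$ be an integer such that $c_1(B_k)\cdot D\ge0$ for $k<n$, and $\Hom^j(M,E)=0$ for $j>b-n+1$. Then $c_1(B_k)\cdot D=0$ for $k<n$, and
$$
\Ext^2(B_n,F)=0,\qquad c_1(B_n)\cdot D\le\dim\Hom^{b-n+1}(M,E).
$$
\end{lem}

\begin{proof}
Take $k\le n$, and suppose that $\Hom(B_{k-1},F)=0$, as is true for $k\ll0$. Lemma \ref{lem:ss} gives $\Ext^2(B_k,F)=0$, and then
$$c_1(B_k)\cdot D\le\dim\Ext^1(B_k,F)\le\dim\Hom^{b-k+1}(M,E).$$
If $k<n$, all three terms vanish. So $\Hom(B_k,F)=0$, and the induction continues.
\end{proof}

To verify tightness we use two observations. Suppose that $\Ext^2(B,F)=0$. First, by \eqref{eq:euler},
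\begin{equation}\label{eq:obs1}
\dim\Ext^1(B,F)=c_1(B)\cdot c_1(F)+\dim\Hom(B,F).
\end{equation}
Next, suppose that every $\sigma\in\Omega$ is a quotient of $F$. Then no $\sigma\in\Omega$ is a subobject of $B$, since otherwise $\Ext^2(B,F)$ would surject onto $\Ext^2(\sigma,F)\neq0$. Hence $\Ext^2(B,\cC_\Omega)=0$. For every subobject $A\subset F$ in $\cC_\Omega$, we obtain
\begin{equation}\label{eq:obs2}
\dim\Ext^1(B,F)\ge\dim\Ext^1(B,F/A)\ge c_1(B)\cdot c_1(F/A).
\end{equation}

For $F\in\cA$ of finite length, let $d(F)\in\Z^\Sigma$ be the class of its part supported on $Z_I$. We apply the notation of \S\ref{subsec:height} to $V=\Q^\Sigma$ with the form $\chi$. Let $\Omega$ be of finite type, and suppose that $E\in\cD^{\le b}$ and that $F=\cH^bE$ has finite length. We call $E$ \emph{$\Omega$-semistable} (resp.\ \emph{$\Omega$-stable}) if for every admissible $g\in\Br_\Omega$, the coefficients at $\Omega$ of $d(\cH^b(gE))-\pi_\Omega d(F)$ are $\ge0$ (resp.\ $>0$).

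\begin{lem}\label{lem:finite}
Let $E$ be $\Omega$-semistable, and put $v=\pi_\Omega d(F)$.
\begin{enumerate}
\item For every linear form $\mu$ on $\R^\Sigma$, there is a subobject $A\subset F$ in $\cC_\Omega$ with $\mu(d(F/A))\ge\mu(v)$. If $E$ is $\Omega$-stable and $\mu$ is non-zero on $\R^\Omega$, the inequality can be made strict.
\item Suppose that every $\sigma\in\Omega$ is a quotient of $F$. Then \eqref{eq:tight} holds with $D=c_1(v)$. If $E$ is $\Omega$-stable, then $F$ is $D$-tight.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $w\in W_\Omega$ with $\mu(w[\sigma])\ge0$ for all $\sigma\in\Omega$. By Lemma \ref{lem:tilt} (iii),
$$d(F/A_w)=w\,d(\cH^b(T_w^{-1}E))=v+\sum_{\sigma\in\Omega}h_\sigma\,w[\sigma].$$
Here $h_\sigma\ge0$, and $h_\sigma>0$ in the stable case. This gives (i). For (ii), take $\mu=c_1(B)\cdot c_1(-)$. Use \eqref{eq:obs1} if $\mu$ vanishes on $\R^\Omega$, and use (i) and \eqref{eq:obs2} otherwise.
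\end{proof}

\subsection{Test objects}

We call $E$ a \emph{test object} if it satisfies (A) and the following condition.
\begin{itemize}
\item[(B)] There is a thin object $M$ with $\Hom^{\ge2}(M,E)=0$ and with this property: if $g\in\Br_\Sigma$, and the top cohomology object $\cH^b(gE)\neq0$ has finite length and $b\ge1$, then $\cH^b(gM)$ is isomorphic to a non-zero quotient of it.
\end{itemize}

\begin{lem}\label{lem:test}
The following are test objects.
\begin{enumerate}
\item A locally free projective generator $\cP$ of $\cA$ over an affine neighborhood of $f(Z_I)$.
\item The object $\Phi(\OO_R)$, where $\Phi\in G_J$ for a finite set $J\supset I$, and $R\not\subset Z_J$ is a smooth very ample curve.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Condition (A) is clear. Take a non-zero function $u$ vanishing on $f(Z_I)$, and let $M$ be the cone of $u\colon\cP\to\cP$. Endomorphisms of $\cP$ are determined by their restrictions to the complement of $Z_I$, where $g$ acts as the identity. So $gM$ is the cone of multiplication by $u$ on $g\cP$. With $F=\cH^b(g\cP)$, we get $\cH^b(gM)=F/uF\neq0$.

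(ii) Let $\beta$ be as in (A). The cohomology sheaves of the spherical object $\Phi^{-1}\beta$ are rigid by Lemma \ref{lem:ss} (i). So the non-zero ones have one-dimensional support. By \eqref{eq:curve} for $R$, they lie in degrees $\ge0$. Since $\Phi$ has bounded amplitude, (A) follows.

Take a reduced divisor $\mathfrak d\subset R\setminus Z_J$ of large degree, and put $M=\Phi(\OO_R(-\mathfrak d))$. Then $\Hom^{\ge2}(M,E)=0$. We have a triangle $gM\to gE\to\OO_{\mathfrak d}$, and the cohomology of $gM$ in non-zero degrees is supported on $Z_J$. Therefore
\begin{equation}\label{eq:same}
\cH^k(gM)\cong\cH^k(gE)\qquad(k\neq0),
\end{equation}
which proves (B).
\end{proof}

\begin{prop}\label{prop:nostable}
Let $E\in\cD^{\le b}$ be a test object with $b\ge1$. Suppose that $F=\cH^bE$ is non-zero of finite length, and that $E$ is $\Omega$-stable. Then $\chi(\sigma,\pi_\Omega d(F))>0$ for some $\sigma\in\Sigma$.
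\end{prop}

\begin{proof}
Suppose not. Each affine Cartan matrix has a positive null vector. So $\pi_\Omega d(F)$ lies in the radical, and its first Chern class is zero. By Lemma \ref{lem:full}, we may assume that every $\sigma\in\Omega$ is a quotient of $F$. The object $F$ is still non-zero, and it is $0$-tight by Lemma \ref{lem:finite}. Apply Lemma \ref{lem:layers} with $n=b$ to the object $M$ of (B). We get $\Ext^2(\cH^bM,F)=0$. But this space is dual to $\Hom(F,\cH^bM)$, which is non-zero by (B).
\end{proof}

\begin{cor}\label{cor:kill}
Let $E$ be a test object and $m\ge0$. If $\cH^kE$ has finite length for all $k>m$, then $gE\in\cD^{\le m}$ for some $g\in\Br_\Sigma$.
\end{cor}

\begin{proof}
Take the least $b\ge m$ for which there is an admissible element, and suppose that $b>m$. Among admissible $g$ and subsets $\Omega$ of finite type, minimize first $|\pi_\Omega d(\cH^b(gE))|$ and then $\#\Omega$. By Lemma \ref{lem:harmonic} (ii), $gE$ is $\Omega$-stable. Let $\sigma$ be given by Proposition \ref{prop:nostable}. By Lemma \ref{lem:harmonic}, $\Omega\cup\{\sigma\}$ is of finite type and gives a smaller value. This is a contradiction.
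\end{proof}

\section{Autoequivalences associated with ADE configurations}\label{sec:ADE}

\begin{thm}\label{thm:ADE}
For an ADE configuration $I$, the homomorphism $\Gamma_I\to G_I$ is injective.
\end{thm}

\begin{proof}
By Lemma \ref{lem:bernstein}, an element of the kernel has the form $\gamma L$, with $\gamma$ in the image of $\Br_\Sigma$ and $L\in\Pic S$. The bundle $L$ is trivial outside $Z_I$, so it also lies in that image. Hence it suffices to show that $\Br_\Sigma$ acts faithfully. We may assume that $Z_I$ is connected. Take $\cP$ as in Lemma \ref{lem:test} (i). We shall prove that $\gamma\cP\cong\cP$ implies $\gamma=1$.

Apply \S\ref{subsec:height} to the group $\Br_\Sigma$ and its subgroups $\Br_\Omega$, with
$$d^0(g)=0,\qquad d^k(g)=d(\cH^k(g\cP))\quad(k\ge1).$$
Every coset $x$ has a representative $g$ with $g\cP\in\cD^{\le b(x)}$. Indeed, if $x$ has type $\Omega$, the higher cohomology objects lie in $\cC_\Omega$, and $T_{w_0}^{-1}\cC_\Omega=\cC_\Omega[1]$ for the longest element $w_0\in W_\Omega$. If $b(x)\ge1$ and $x$ is semistable or stable, then $g\cP$ is $\Omega$-semistable or $\Omega$-stable respectively, by Remark \ref{rem:stable}.

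\medskip\noindent\emph{Step 1.} Let $x\notin\cX_0$ be nef. Then $L(x)\neq\emptyset$. Otherwise $x$ would contain a stable nef coset with the same $b\ge1$, contrary to Proposition \ref{prop:nostable}.

\medskip\noindent\emph{Step 2.} We show that $L(x)$ is connected. Let $\Omega$ be the type of $x$, and put $b=b(x)$. By Lemmas \ref{lem:full} and \ref{lem:confluence}, $x$ has a unique $\Omega$-full representative $g_+$. Put $F_+=\cH^b(g_+\cP)$. Let $\Pi\subset\R^\Omega$ be the convex hull of the vectors
$$d(F_+/A)-v(x)\qquad(A\subset F_+,\ A\in\cC_\Omega).$$

In a connected component of $L(x)$, choose $y$ of minimal height, and among these one of maximal type $\Omega'$. We shall show that $y$ is determined by $g_+$ and $\Pi$. Put $\zeta=v(y)-v(x)$. The coset $y$ is semistable, and by Lemma \ref{lem:harmonic} (ii) we have
\begin{equation}\label{eq:anti}
\chi(\sigma,\zeta)=0\quad(\sigma\in\Omega'),\qquad\chi(\sigma,\zeta)<0\quad(\sigma\in\Omega\setminus\Omega').
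\end{equation}
Let $g$ be the $\Omega'$-full representative of $y$, and put $F=\cH^b(g\cP)$. Choose $w\in W_\Omega$ of maximal length such that $T_wg$ is admissible.

We claim that $T_wg=g_+$. If not, \eqref{eq:round} gives a non-zero $B\in\cC_\Omega$ with $\Hom^{\le1}(g\cP[b],B)=0$. Hence $\Hom(F,B)=\Ext^1(F,B)=0$. As $g$ is $\Omega'$-full, $B\notin\cC_{\Omega'}$. Serre duality, Lemma \ref{lem:finite} (ii) and \eqref{eq:anti} now give the contradiction
$$0=\dim\Ext^1(B,F)\ge-\chi(B,\zeta)>0.$$
So $T_wg=g_+$, and $T_wF=F_+/A_w$ by Lemma \ref{lem:tilt} (iii).

Put $\xi=w\zeta$. By Lemma \ref{lem:finite} (i), $v(y)$ lies in the convex hull of the $d(F/A')$ with $A'\in\cC_{\Omega'}$. By Lemma \ref{lem:tilt} (iii), $T_w$ sends $F/A'$ and all of $\cC_{\Omega'}$ into $\cA$. Thus $T_w(F/A')$ is a quotient of $F_+$ by an object of $\cC_\Omega$, and $\xi\in\Pi$.

By \eqref{eq:anti}, $\chi(\xi,-)$ is $\ge0$ on the objects of $\cC_\Omega$ which are torsion for $T_w\cA$, and $\le0$ on the torsion free ones. For any $A\subset F_+$ in $\cC_\Omega$, it follows that
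$$\chi(\xi,A)\le\chi(\xi,A\cap A_w)\le\chi(\xi,A_w).$$
Hence $\chi(\xi,F_+/A)\ge\chi(\zeta,F)=\chi(\xi,\xi)$. So $\xi$ is the point of $\Pi$ nearest to the origin.

Now $\zeta$ is the antidominant vector in the orbit of $\xi$, and it determines $\Omega'$. The element $w$ is the only one with $w\zeta=\xi$ and $w[\sigma]>0$ for all $\sigma\in\Omega'$. So $y=(\Omega',\Br_{\Omega'}T_w^{-1}g_+)$ does not depend on the chosen component, and $L(x)$ is connected.

\medskip\noindent\emph{Step 3.} By Proposition \ref{prop:morse}, $\cX_0$ is connected. If $\gamma\cP\cong\cP$, then $\cX_0$ contains the cosets of type $\emptyset$ given by $1$ and $\gamma$.

We apply Lemma \ref{lem:confluence} with $b=0$ and $\Omega=\Sigma$. Its assumption holds, because $\cH^0(g\cP)$ has full support and so has a quotient in $\Sigma$, while all proper subsets of $\Sigma$ are of finite type. Both $1$ and $\gamma$ are $\Sigma$-full. Choose admissible representatives along a path in $\cX_0$ between them. We see that $\gamma$ reaches $1$ by moves. No move starts from $\gamma$, so $\gamma=1$.
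\end{proof}

\section{Autoequivalences associated with arbitrary configurations}\label{sec:general}

\begin{thm}\label{thm:J}
Let $J$ be a finite set of irreducible curves $C$ with $K_S\cdot C=0$. Then $\Gamma_J\to G_J$ is an isomorphism.
\end{thm}

\subsection{Notation and the setting}

Let $V$ be the space of $\Q$-divisors on $S$, with the basis of irreducible curves and the form $(D,D')=-D\cdot D'$. By adjunction, the subsets of $J$ of finite type are the ADE configurations in $J$. By Theorem \ref{thm:ADE}, the corresponding groups $\Gamma_I$ are subgroups of $\Gamma_J$. Note that $\Gamma_\emptyset=\Pic S$.

Fix $\Phi\in G_J$ and a smooth very ample curve $R\not\subset Z_J$, and put $E=\Phi(\OO_R)$. For $g\in\Gamma_J$, let $d^k(g)$ be the support cycle of the sheaf $H^k(gE)$. It is supported on $Z_J$ for $k\ne0$, and $d^0(g)-R$ is effective and supported on $Z_J$. By Lemma \ref{lem:locus} (ii), we are in the situation of \S\ref{subsec:height}.

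Here $v(x)$ is a non-zero effective $\Q$-divisor, and $x$ is nef if $v(x)\cdot C\ge0$ for all $C\in J$. A coset in $\cX_0$ has $v(x)=R$, and hence has type $\emptyset$.

\begin{prop}\label{prop:tight}
Let $x$ be a stable coset of type $I$, and put $b=b(x)$. Then $x$ has a representative $g$ such that, for the heart $\cA_I$, we have $gE\in\cD^{\le b}$ and $\cH^b(gE)$ is $v(x)$-tight.
\end{prop}

\begin{proof}
For $g\in x$ and $k>b$, the object $\cH^k(gE)$ has finite length. By Lemmas \ref{lem:bernstein} and \ref{lem:test} and Corollary \ref{cor:kill}, $x$ has a representative with $gE\in\cD^{\le b}$. Take any such $g$, and put $F=\cH^b(gE)$. We claim that for every non-zero $\eta\in\R^I$, there are a subobject $A$ and a quotient $A'$ of $F$, both in $\cC_\Sigma$, with
\begin{equation}\label{eq:directions}
\eta\cdot c_1(F/A)>0,\qquad\eta\cdot c_1(A')>0.
\end{equation}

Choose $w\in W_I$ such that $\eta'=w^{-1}\eta$ is nef on $Z_I$, and choose $C_0\in I$ with $\eta'\cdot C_0>0$. By Lemma \ref{lem:tilt} (iv), the heart $\cB=T_w(\Coh S)$ defines a torsion pair in $\cA_I$. Let $A\subset F$ be the torsion part. It is supported on $Z_I$, and $F'=T_w^{-1}(F/A)$ is the top cohomology sheaf $H^b(T_w^{-1}gE)$. By Remark \ref{rem:stable}, the cycle of $F'$ is $v(x)+\sum_{C\in I}h_CC$ with all $h_C>0$. Thus $\eta\cdot c_1(F/A)=\eta'\cdot c_1(F')>0$.

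The quotient sheaf $Q=F'\otimes\OO_{C_0}$ has support $C_0$. Since $\cA_I\cap\cB$ is closed under quotients in $\cB$, it contains $T_wQ$. Let $A'$ be the image of $F\to T_wQ$ in $\cA_I$. It is a subobject of a torsion free object, so it lies in $\cB$. Hence $T_w^{-1}A'$ is a sheaf supported on $Z_I$, and it surjects onto $Q$. This gives $\eta\cdot c_1(A')>0$, and the claim is proved.

By the second inequality in \eqref{eq:directions}, $F$ has quotients $A_1,\dots,A_r\in\cC_\Sigma$ such that the $c_1(A_l)$ span $\R^I$ and $\sum a_lc_1(A_l)=0$ for some $a_l>0$. Then $\sum a_l[A_l]$ lies in the radical, which $W_\Sigma$ fixes. Suppose that $u\in W_\Sigma$ and $T_ugE\in\cD^{\le b}$. By Lemma \ref{lem:tilt} (iii), all the $u[A_l]$ are effective. Their weighted sum is fixed, so they have only finitely many possible values, and these values determine $u$.

Therefore Lemma \ref{lem:full} applies with $\Omega=\Sigma$, and we may assume that every $\sigma\in\Sigma$ is a quotient of $F$. Let $B$ be thin with $\Ext^2(B,F)=0$, and let $\eta$ be the orthogonal projection of $c_1(B)$ to $\R^I$. If $\eta=0$, then $c_1(B)\cdot c_1(F)=c_1(B)\cdot v(x)$, and we use \eqref{eq:obs1}. Otherwise \eqref{eq:obs2} and \eqref{eq:directions} give
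$$\dim\Ext^1(B,F)\ge c_1(B)\cdot v(x)+\eta\cdot c_1(F/A)>c_1(B)\cdot v(x).$$
So $F$ is $v(x)$-tight.
\end{proof}

Below we repeatedly use the following remark. For a thin object $M$, the objects $\cH^kM$ and $H^kM$ agree outside $Z_I$. So their first Chern classes have the same intersection with any divisor orthogonal to $I$.

\subsection{The generators}

\begin{prop}\label{prop:generate}
A stable nef coset $x$ lies in $\cX_0$, and $g\Phi\in\Pic S$ for its representatives $g$.
\end{prop}

\begin{proof}
Take $g$ as in Proposition \ref{prop:tight}, and put $b=b(x)$ and $v=v(x)$. Let $R'\in|R|$ be general, and put $M=g\Phi(\OO_{R'})$. Then $\Hom^j(M,gE)$ has dimension $R\cdot R$ for $j=1$, and vanishes otherwise. Since $x$ is nef, we have $c_1(\cH^kM)\cdot v\ge0$ for $k<0$, and $c_1(\cH^0M)\cdot v\ge R\cdot v$. Lemma \ref{lem:layers} with $n=0$ gives
$$0<R\cdot v\le\dim\Hom^{b+1}(M,gE).$$
Hence $b=0$. As $v-R$ is effective, we get $v=R$. So $x\in\cX_0$, it has type $\emptyset$, and the heart is $\Coh S$.

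Thus $gE$ has no cohomology in positive degrees, and $H^0(gE)$ has cycle $R$. For $k<0$, Lemma \ref{lem:ss} (i) and \eqref{eq:same} show that $\Ext^1(H^k(gE),H^0(gE))=0$. By \eqref{eq:euler}, $c_1(H^k(gE))\cdot R\le0$. We conclude that $\Supp(gE)$ meets $Z_J$ in a finite set.

For a point $p\in Z_J$ outside this set, $(g\Phi)^{-1}(\OO_p)$ is orthogonal to $\OO_R$. By \eqref{eq:curve}, its support contains no curve. Lemma \ref{lem:locus} now shows that $Z(g\Phi)=\emptyset$ and $g\Phi\in\Pic S$.
\end{proof}

\begin{cor}\label{cor:surj}
The homomorphism $\Gamma_J\to G_J$ is surjective.
\end{cor}

\begin{proof}
Choose a coset of minimal height, and among these one of minimal type. It is stable, and it is nef by Lemma \ref{lem:harmonic}. Apply Proposition \ref{prop:generate}.
\end{proof}

\subsection{The relations}

From now on we take $\Phi=\mathrm{id}$, so that $E=\OO_R$.

\begin{prop}\label{prop:link}
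For every coset $x$, the set $L(x)$ is empty or connected.
\end{prop}

\begin{proof}
Let $I$ be the type of $x$, and put $b=b(x)$. In a connected component of $L(x)$, choose $y$ of minimal height, and among these one of minimal type. Then $y$ is stable. By Lemma \ref{lem:harmonic} (ii), the divisor $\zeta=v(y)-v(x)\in\Q^I$ is nef on $Z_I$. Let $y'$ and $\zeta'$ be obtained in the same way from any component. We must connect $y$ and $y'$ in $L(x)$.

Take representatives $g,g'$ of $y,y'$ as in Proposition \ref{prop:tight}, and put $\gamma=gg'^{-1}\in\Gamma_I$. It acts on first Chern classes of thin objects by some $w\in W_I$. Choose $m>0$ and the pull-back $N$ of an ample divisor on the contraction of $Z_I$, such that $m\zeta+N$ and $m\zeta'+N$ are integral and base point free. First choose a general $P\in|m\zeta+N|$, and then a general $P'\in|m\zeta'+N|$. Put
$$M'=\gamma^{-1}\OO_P,\qquad M=\gamma\,\OO_{P'}.$$
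Their cohomology sheaves in non-zero degrees are supported on $Z_I$.

\medskip\noindent\emph{Step 1.} We show that
\begin{equation}\label{eq:nolayers}
c_1(H^kM)\cdot\zeta=0\quad(k\neq0),\qquad c_1(H^0M)\cdot v(y)\le P'\cdot v(y').
\end{equation}
The divisor $P'$ is orthogonal to the curves in the type of $y'$. By the equality case of \eqref{eq:curve}, the space $\Hom^j(M,gE)=\Hom^j(\OO_{P'},g'E)$ vanishes for $j>b+1$, and has dimension $P'\cdot v(y')$ for $j=b+1$. For $k\neq0$ we have
$$c_1(H^kM)\cdot v(y)=c_1(H^kM)\cdot\zeta\ge0.$$
So Lemma \ref{lem:layers} applies to $M$ and $gE$ with $n=0$. It gives all of \eqref{eq:nolayers} except the case $k>0$.

The same argument for $M'$ and $g'E$ gives $c_1(H^kM')\cdot P'=0$ for $k<0$. Since $P'$ was chosen after $P$, the equality case of \eqref{eq:curve} yields $\Hom^{\le0}(\OO_{P'},M'\otimes\omega_S)=0$. By Serre duality,
$$\Hom^{\ge2}(\OO_P,M)=\Hom^{\ge2}(M',\OO_{P'})=0.$$
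Now \eqref{eq:curve} gives the case $k>0$.

\medskip\noindent\emph{Step 2.} By \eqref{eq:nolayers}, we have
$$wP'\cdot v(y)=c_1(M)\cdot v(y)=c_1(H^0M)\cdot v(y)\le P'\cdot v(y').$$
Since $N$ and $v(x)$ are orthogonal to $I$, this says that $w\zeta'\cdot\zeta\le\zeta'^2$. Exchanging $y$ and $y'$, we get $w\zeta'\cdot\zeta\le\zeta^2$. Hence $(\zeta-w\zeta')^2\ge0$, and negative definiteness gives $\zeta=w\zeta'$. Both $\zeta$ and $\zeta'$ are nef on $Z_I$, so $\zeta=\zeta'$.

\medskip\noindent\emph{Step 3.} Put $I_0=\{C\in I\mid\zeta\cdot C=0\}$. The cycle of $H^0M$ is $P'+D$, with $D$ effective and supported on $Z_I$. We have
$$(P'+D)\cdot\zeta=wP'\cdot\zeta=P'\cdot\zeta,$$
so $D\cdot\zeta=0$. Together with \eqref{eq:nolayers}, this shows that $\Supp M$ contains no curve of $I\setminus I_0$.

Let $p$ be a general point of such a curve. Then $\gamma^{-1}(\OO_p)$ is orthogonal to $\OO_{P'}$. By \eqref{eq:curve}, its support contains no curve of $I\setminus I_0$ either. So $p\notin Z(\gamma)$ by Lemma \ref{lem:locus}, and $Z(\gamma)\subset Z_{I_0}$.

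Corollary \ref{cor:surj} for $I_0$ and Theorem \ref{thm:ADE} for $I$ now show that $\gamma\in\Gamma_{I_0}$. Thus $y$ and $y'$ lie in one coset of type $I_0$. This coset has the same height as $y$, so it belongs to $L(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:J}]
It remains to prove injectivity. Let $x\notin\cX_0$ be nef. By Remark \ref{rem:stable} and Proposition \ref{prop:generate}, $L(x)$ is non-empty. It is connected by Proposition \ref{prop:link}. So $\cX_0$ is connected by Proposition \ref{prop:morse}.

All elements of $\cX_0$ have type $\emptyset$, so no two of them are comparable. Hence $\cX_0$ consists of the single coset $\Pic S$. If $\gamma\in\Gamma_J$ acts trivially, then $(\Pic S)\gamma\in\cX_0$. Therefore $\gamma\in\Pic S$, and $\gamma=1$.
\end{proof}

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:auteq}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
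By Lemma \ref{lem:locus}, $G(S)$ is the union of the groups $G_J$ of Theorem \ref{thm:J}. A word involves only finitely many curves. So Theorem \ref{thm:J} gives all the assertions for $\Lambda=\Pic S$.

For general $\Lambda$, let $\Gamma'$ be the group given by the presentation for $J$ and $\Lambda$. Let $L\in\Pic S$ act on $\Gamma'$ by fixing $\Lambda$ and sending $T_{C,a}$ to $T_{C,a+L\cdot C}$. The elements $(L^{-1},L)$ with $L\in\Lambda$ form a central subgroup of $\Gamma'\rtimes\Pic S$, which meets $\Gamma'$ trivially. The quotient by it is the group presented for $J$ and $\Pic S$. Hence $\Gamma'$ embeds in that group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:auteq}]
(i) We use the trichotomy of \cite[Theorem 1.1 (iii), \S4]{Ue19}. It says that on such a surface every autoequivalence sends a general $\OO_p$ to $\OO_{\varphi(p)}[i]$, where $\varphi$ is a birational self-map which is a $K$-equivalence. Such a map is an isomorphism in codimension one \cite[Lemma 4.2]{Ka02}, and hence an automorphism of the surface. Therefore
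$$\Auteq D(S)=(G(S)\rtimes\Aut S)\times\Z[1],$$
and Theorem \ref{thm:main} applies.

(ii) Here $\kappa(S)\neq0$. By \cite[Theorem 3.11]{Ue16}, the action on the even cohomology of a smooth fiber maps $\Auteq D(S)$ onto the stated subgroup of $\SL(2,\Z)$. By the same theorem, an element of the kernel is, away from the reducible fibers, a composition of an automorphism, an even shift and a line bundle of fiber degree $0$. After removing the automorphism and the shift, it lies in $G(S)$. By Theorem \ref{thm:main}, it is then a product of twists and an element of $\Lambda$, and these products form the group $\Gamma(\Lambda)$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{exa}
Let $C$ and $C'$ be the components of a fiber of type $\mathrm{I}_2$, $\mathrm{III}$ or ${}_m\mathrm{I}_2$. Their classes generate a group $\Lambda\cong\Z^2$. Put
$$t_1=T_{C,-1},\quad t_2=T_{C,0},\quad t_3=T_{C',-1},\quad t_4=T_{C',0}.$$
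By (R2), these elements generate $\Lambda$ and all the twists $T_{C,a}$ and $T_{C',a}$. Since $C\cdot C'=2$, there are no relations (R3) or (R4). The remaining relations say exactly that $t_1t_2t_3t_4=\OO_S(C+C')$ is central. So in all three cases the twists generate the product of $\Z$ and a free group of rank $3$.
\end{exa}

\begin{exa}
Let $X$ be a K3 surface whose Picard lattice $\Lambda$ is even unimodular of rank $10$. It has exactly ten $(-2)$-curves $C_1,\dots,C_{10}$. They form the hyperbolic diagram $E_{10}$ and a basis of $\Lambda$. Let $S$ be the blow-up of $X$ at a very general point. Then $S$ has the same $(-2)$-curves, no non-trivial automorphism, and $K_S^2=-1$. Theorem \ref{thm:auteq} (i) gives
$$\Auteq D(S)\cong\Gamma(\Lambda)\times\Z^2,$$
where $\Z^2$ is generated by $\omega_S$ and the shift.

Conjugating by the dual basis of $\Lambda$, we reduce to the generators $T_i=T_{C_i,-1}$. Thus $\Gamma(\Lambda)$ is generated by the Artin group of type $E_{10}$ and the lattice $\Lambda$, subject only to
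$$T_iL=LT_i\quad(L\cdot C_i=0),\qquad T_iLT_i=L\otimes\OO_S(C_i)\quad(L\cdot C_i=1).$$
\end{exa}

\end{document}
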